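\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,stmaryrd}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bI}{\mathbb{I}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fZ}{\mathfrak{Z}}
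\newcommand{\sG}{\mathscr{G}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\llb}{\llbracket}
\newcommand{\rrb}{\rrbracket}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\length}{length}

\title{Tame trivial zeros and the Iwasawa main conjecture for unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the characteristic ideal of the Selmer group of a residually irreducible Hida family on a unitary group of any rank divides its $p$-adic $L$-function. The divisibility is integral and holds in all variables, including the cyclotomic one. No Euler system is used. The proof rests on a choice of test sections at auxiliary primes, which produces an Eisenstein congruence at a trivial zero.
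\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Iwasawa--Greenberg main conjecture \cite{Gre} predicts that the $p$-adic $L$-function of a Hida family generates the characteristic ideal of its Selmer group. It is a principal motivation for constructing explicit families, such as Klingen Eisenstein families \cite{Wan15} and families of theta lifts \cite{Liu}. Congruences between such families and cusp forms bound Selmer groups from below \cite{Wil,HT,SU,Hsi,CLW}. This needs a non-vanishing result modulo $p$, which is known only in small rank. Upper bounds usually come from Euler systems with explicit reciprocity laws \cite{Kat,KLZ}, again in small rank. In general rank, Wan \cite{Wan19} showed that the vanishing of a central value forces a Selmer group to be infinite, and Liu--Tian--Xiao \cite{LTX} proved an anticyclotomic divisibility for Rankin--Selberg products. In this paper we prove the upper bound for standard $L$-functions of unitary groups of every rank and signature, in all variables.

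Let $F$ be a totally real field of degree $d$, $K$ a quadratic CM extension of $F$, and $p$ an odd prime totally split in $K$. Let $\Gamma\cong\bZ_p^{d+1}$ be the Galois group of the compositum of the cyclotomic and anticyclotomic towers of $K$, with tautological character $\Psi$. Let $H$ be a unitary group for $K/F$ of signature $(r,n-r)$ as in \cite{Wan15}. Consider a cuspidal Hida eigenfamily on $H$ with coefficients in a normal local domain $\bI$ over a $p$-adic ring of integers $\cO$. Put
\[
\Lambda=\bI\llb\Gamma\rrb,\qquad \Lambda^{\ur}=\Lambda\widehat\otimes_{\cO}\cO^{\ur},\qquad T=T_0\otimes_{\bI}\Lambda(\Psi),
\]
where $\cO^{\ur}$ is the completed maximal unramified extension and $T_0$ is the Galois representation of the family, twisted by a fixed character. We assume:
\begin{itemize}
\item[(Irr)] $n\ge2$ and the residual representation of $T$ is absolutely irreducible.
\item[(Ord)] For each $\fp\mid p$, the step of the ordinary filtration prescribed by the signature (of rank $r$ or $n-r$) is a direct summand $T^+_\fp$ of $T$.
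\item[(Con)] The family satisfies the hypotheses of \cite[Theorem 1.1]{Wan15}, under which its $p$-adic $L$-function and its Klingen Eisenstein family are constructed.
\end{itemize}
When $H$ is definite, (Ord) is empty. The hypotheses in (Con) concern classical points and eigenprojectors, and what we use from that construction is listed in \S\ref{sec:facts}.

With $A=T\otimes_\Lambda\Lambda^\vee$ and $A_\fp^+=T_\fp^+\otimes_\Lambda\Lambda^\vee$, let $X$ be the Pontryagin dual of
\[
\Sel(A)=\ker\Big(H^1(K,A)\to\prod_{w\nmid p}H^1(I_w,A)\times\prod_{\fp\mid p}H^1(K_\fp,A/A_\fp^+)\Big).
\]
Let $\cL\in\Lambda^{\ur}$ be the doubling $p$-adic $L$-function (see \S\ref{sec:facts}). It is nonzero and interpolates the values $L^{S_0}(V_y^\vee(1),0)$, where $V_y$ runs over specializations of $T$ and $S_0$ is the set of bad places. For indefinite $H$, it is normalized by clearing the denominator of the eigenprojector with any nonzero element of the congruence ideal.

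\begin{thm}\label{thm:main}
Assume \textup{(Irr)}, \textup{(Ord)} and \textup{(Con)}. Then $X$ is a torsion $\Lambda$-module and its characteristic ideal divides $\cL$. That is, for every height one prime $\fP$ of $\Lambda^{\ur}$, including those above $p$,
\[
\length_{\fP}(X\otimes_\Lambda\Lambda^{\ur})\le\ord_{\fP}(\cL).
\]
\end{thm}

The proof also controls every specialization. Let $P_{S_0}\in\Lambda$ be the product of the Euler factors of $T^\vee(1)$ at the places in $S_0$ not above $p$.

\begin{thm}\label{thm:points}
Under the same assumptions, let $y:\Lambda\to\cO'$ be a continuous homomorphism to the ring of integers of a finite extension of $\bQ_p$, such that $\cL(y)P_{S_0}(y)\ne0$. Then $\Sel(V_y/T_y)$ is finite, and
\[
\length_{\cO'}\Sel(V_y/T_y)\le\ord_{\cO'}\big(\cL(y)P_{S_0}(y)\big).
\]
\end{thm}

Both theorems are proved in \S\ref{sec:end}. We do not prove the opposite divisibility, and we do not restore the Euler factors at $S_0$ in $\cL$.

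For the proof, we twist $T$ by characters of $p$-power order ramified at auxiliary primes that are congruent to $1$ modulo growing powers of $p$, and pass to a limit. This adds variables to the determinant $D$ of the Selmer complex. Suitable test sections extend $\cL$ and the Klingen family on $\U(r+1,n-r+1)$ to the same variables. We then add one more prime whose Euler factor has a zero, so that $\cL$ and $D$ acquire a common trivial zero. We arrange that the Klingen family does not vanish along this zero, by computing one of its periods, and that the divisor of $D$ is smooth at a chosen point of it. By Ribet's method, any component of the divisor of $\cL$ through the trivial zero lies in the divisor of $D$. The latter has only one component at the chosen point, so $D$ divides $\cL$ there. In this way a lower bound near a trivial zero yields the upper bound.

Several ingredients come from earlier work. Tame families of $L$-values appear in Kriz--Nordentoft \cite{KN}. The limits of Galois cohomology groups are those of Sweeting \cite{Swe}, and the use of bounded denominators under an ultrafilter follows Pan and Newton--Thorne \cite{NT}. The closest use of tame deformations is in the announced $p$-converse theorem \cite{OA}, as explained by Burungale--Tian \cite{BT}. There a Frobenius element is chosen to obstruct first order liftings of Selmer classes, and congruences give lower bounds over the deformation. Lemma~\ref{lem:move} is a version of that choice. Our last auxiliary prime is a Kolyvagin prime as in \cite{MR}, and Proposition~\ref{prop:Ribet} is a form of the lattice construction in \cite{Wil,SU}. Upper bounds have been derived from congruences and Eisenstein classes, by way of Euler systems, by Urban \cite{Urb} and Sangiovanni Vincentelli--Skinner \cite{SS}.

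\section{Test sections at auxiliary places}

\subsection{The setting and notation}\label{sec:setting}

We write $c$ for complex conjugation, $\epsilon$ for the cyclotomic character (of Hodge--Tate weight $1$), $\eta$ for the quadratic character of $K/F$, and $\Frob_w$ for the arithmetic Frobenius. For a representation $V$ put $V^*=V^\vee(1)$, and at an unramified place put
\[
P_w(V)=\det(1-q_w^{-1}\Frob_w\mid V),
\]
the inverse Euler factor of $L(V^*,0)$. We have $T^c\cong T^\vee\otimes\theta$, where the polarization character $\theta$ extends to $G_F$. We may assume that $\bI$ and $\cO$ have the same residue field.

A set of places of $F$ also denotes the set of places of $K$ above it. The set $S_0$ contains the places above $p$, all places where the data ramify, and at least one place not above $p$. Fix a split place $v_1\notin S_0$, and a finite set $S\supset S_0\cup\{v_1\}$ whose places generate the class group of $K$. Put
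\[
K_N=K\big(\mu_{p^N},(\cO_{K,S}^\times)^{1/p^N}\big),\qquad K_\infty=\bigcup_NK_N.
\]
An \emph{auxiliary set of level $N$} is a finite set $Q$ of places of $F$ outside $S$ which split completely in $K_N$. By class field theory, the maximal abelian extension of $K$ of exponent $p^N$ which is split at $S$ and unramified outside $Q$ has Galois group
\[
\Delta_{Q,N}=\prod_{w\mid Q}k_w^\times/p^N .
\]
Let $\nu_Q$ be the tautological character of $G_K$ with values in this group.

Write $H=H_n=\U(W)$. Let $W_1$ be a positive definite line, unimodular at $p$, and put
\[
H'=H_{n+1}=\U(W\oplus W_1),\qquad G=\U(W\oplus W_1\oplus-W_1).
\]
For $m\in\{n,n+1\}$ we have the doubling embedding $\iota:H_m\times H_m\to\U(m,m)$, and the Siegel parabolic subgroup $P_m$ stabilizing the diagonal. The set $P_m\iota(H_m\times1)$ is open. We also write $\iota$ for the embedding $G\times H\to\U(n+1,n+1)$.

\subsection{Some facts about the doubling construction and Hida theory}\label{sec:facts}

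We first recall the construction of \cite[\S\S3--5]{Wan15}. See also \cite{Shi} for the pullback formulas, and \cite{EHLS,Wan19} for their formulation on Igusa towers.

There is a Zariski dense set $\cX$ of points $y$ of $\Lambda^{\ur}$ at which the family is classical of scalar weight $k>2(n+1)$. Put $s=(k-n-1)/2$. The representation $V_y$ is pure of weight $2s$. Its Hodge--Tate weights at each $\fp$ are distinct, at least $1$ on $V_y^+$, and at most $-2s-1$ on $V_y/V_y^+$.

To $y$ is attached a unitary Hecke character $\tau$, such that $\tau|\cdot|^{k/2}$ varies $\Lambda$-adically. For $m=n,n+1$ there is a holomorphic Siegel Eisenstein series $\cE_m$ of weight $k$ on $\U(m,m)$. It is attached to a section $f=\otimes f_v$ on which $P_m$ acts through $\tau|\cdot|^{k/2}\circ\det$. For $v\notin S_0$ the section is spherical, with $f_v(1)=\prod_{i=0}^{m-1}L_v(k-i,\tau|_{\bA_F^\times}\eta^i)$.

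\begin{itemize}
\item[(E1)] At the cusps given by the Levi subgroup of $P_m$, the sections at $S_0\cup\infty$ force the Fourier expansion of $\cE_m$ to be supported on positive definite matrices. Each coefficient is a product of local Jacquet integrals. The normalized product over $S_0\cup\infty$ is the value at $y$ of an element of $\Lambda^{\ur}$. Every other factor is a $p$-integral Laurent polynomial in the values of $\tau|\cdot|^{k/2}$. By the $q$-expansion principle, the $\cE_m$ form a $\Lambda^{\ur}$-adic form.

\item[(E2)] One forms $\cE_m(\iota(g,h))\tau^{-1}(\det h)$, with $g\in H$ if $m=n$ and $g\in G$ if $m=n+1$. In the variable $h\in H$ one applies the ordinary projector and an integral Hecke eigenfunctional attached to the family. At $y$ this is integration against a cusp form $\varphi$ which is spherical outside $S_0$. For $m=n$, a further integral functional in the variable $g$ gives $\cL$. Any choice of the two functionals with $\cL\neq0$ is allowed.

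\item[(E3)] For $m=n+1$ the result is a family $E$ on $G$. At $y$ it is the nonzero ordinary holomorphic Klingen Eisenstein series attached to the section
\[
\cF(g)=\int_{H(\bA_F)}f(\iota(g,h))\,\tau^{-1}(\det h)\,h\varphi\,dh,
\]
and its constant terms are the cusp forms $\cF(g)$ on $H$. For spherical $f_v$, the local integral is $L_v(V_y^*,0)L_v(k-n,\tau|_{\bA_F^\times}\eta^n)$ times the spherical section. The Galois representation of $E$ is $\chi\otimes(T\oplus1\oplus\theta)$, for a character $\chi$ with $\chi\chi^c\theta=\epsilon^{-n-1}$. Its weight at $\fp$ lists the inertial characters of $\chi T_\fp^+$, $\chi$, $\chi\theta$, $\chi T/T_\fp^+$, in this order.
\end{itemize}

For a cusp form $\Phi$ on $H_m$ we have the doubling identity
\begin{equation}\label{eq:doubling}
\int_{[H_m]}\cE_m(\iota(g,h))\tau^{-1}(\det h)\Phi(g)\,dg=\int_{H_m(\bA_F)}f(\iota(g,1))\Phi(hg)\,dg,
\end{equation}
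and its analogue in the variable $h$. On spherical data, the local integral is multiplication by the standard $L$-factor twisted by $\tau$, at the point $(k-m+1)/2$.

We also use the following standard facts.
\begin{itemize}
\item[(H1)] A $p$-adic form on $G$ with coefficients in an Artinian $\cO^{\ur}$-algebra $B$, all of whose constant terms vanish, is a $B$-linear combination of $p$-adic cusp forms \cite{Hid,Lan}.
\item[(H2)] The unramified Hecke algebra of ordinary $p$-adic cusp forms on $G$ of a given tame level is reduced and finite over the weight algebra, and its classical points of very regular weight are dense \cite{Hid}. At such a point the Galois representation $\rho$ is pure, has distinct Hodge--Tate weights, and satisfies $\rho^c\cong\rho^\vee\epsilon^{-n-1}$. It is upper triangular at $\fp$, with diagonal characters $\lambda_{\fp,1},\dots,\lambda_{\fp,n+2}$ on $I_\fp$ given by the weight \cite{Lab,Shin,BLGGT,Car}.
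\item[(H3)] The Galois representation of a holomorphic cuspidal eigenform of discrete series weight on $H'$ has the form $\bigoplus_iV_i\otimes(1\oplus\epsilon\oplus\dots\oplus\epsilon^{k_i-1})$. Each $V_i$ is pure, the summands indexed by $i$ all have the same average weight, and the Hodge--Tate weights are given by the infinitesimal character \cite{Lab,Shin,Car}.
\end{itemize}

\subsection{A special type of test sections}

Let $v\notin S_0$ be a split place, and suppose that $\tau_v$ is at most tamely ramified. Let $U\subset H_m(\cO_v)$ be an open compact set which is left invariant under $H(\cO_v)$. Define $f_U$ to be the section supported on $P_m\iota(U\times1)$ and equal to $1$ on $\iota(U\times1)$. We call a function of $\tau$ \emph{integral} if it is a fixed Laurent polynomial, with coefficients in $\bZ[1/q_v,\mu_{q_v^\infty}]$, in the values of $\tau_v|\cdot|^{k/2}$.

\begin{lem}\label{lem:local}
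\begin{enumerate}
\item We have $f_U(x\,\iota(1,h))=\tau(\det h)f_U(x)$ for $h\in H(\cO_v)$. If $U=H_m(\cO_v)$, then $f_U$ is right invariant under $\iota(U\times1)$, and its local doubling integral is the identity on spherical vectors.
\item The nondegenerate Jacquet integrals of any right translate of $f_U$ are integral.
\item Let $m=n+1$ and $g\in G(F_v)$. The local integral in \textup{(E3)} is a finite sum $\sum_ha_h\cdot h\varphi$ with integral coefficients $a_h$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from $\iota(u,h)=\iota(h,h)\iota(h^{-1}u,1)$ and $f_U(\iota(g,1))=\mathbf 1_U(g)$.

The values of $f_U$ are integral, and its level is independent of $\tau$. By \cite{Kar}, a nondegenerate Jacquet integral equals the integral over a sufficiently large compact subgroup of the unipotent radical. This subgroup depends only on the level and the index of the coefficient. The integral is therefore a finite sum of values of $f_U$ times roots of unity and powers of $q_v$. This proves (2).

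The support of $f_U$ in $P_m\backslash\U(m,m)$ is a compact set of graphs of automorphisms of $W\oplus W_1$. Such a graph meets $-W$ trivially, so it lies in the open orbit of $G\times H$. The orbits of $H$ in that open orbit are closed and free. Hence $h\mapsto f_U(\iota(g,h))$ has compact support. By (1), the integral is a finite sum over $H(F_v)/H(\cO_v)$, which proves (3).
\end{proof}

\subsection{A nonzero period}\label{sec:period}

Fix $y_0\in\cX$. The Igusa tower of $H'$ maps to that of $G$ by taking the product with an ordinary CM abelian variety. On classical forms this induces restriction to $H'$, up to a CM period and a fixed right translation at $p$, which we absorb into the section.

\begin{lem}\label{lem:period}
There is a set $U$ such that, after $f_{v_1}$ is replaced by $f_U$ in $\cE_{n+1}$, the restriction of $E_{y_0}$ to $H'$ is a nonzero cusp form.
\end{lem}

\begin{proof}
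Take $U=H(\cO_{v_1})U_j$, with $U_j$ the principal congruence subgroup of level $j$ in $H'(\cO_{v_1})$. Since $f_U$ is supported on the open orbit, for $g\in H'(\bA_F)$ we have
\[
\cE_{n+1}(\iota(g,h))\tau^{-1}(\det h)=\sum_{\gamma\in H'(F)}f(\iota(h^{-1}\gamma g,1)).
\]
The function $f(\iota(\cdot,1))$ is integrable, and at infinity it is a matrix coefficient of a holomorphic discrete series. So this sum is cuspidal in $g$. Unfolding gives
\[
E_{y_0}(g)=\sum_{\gamma\in H(F)\backslash H'(F)}\cF(\gamma g)(1).
\]
The group $H'$ has a dense orbit on the isotropic lines at every place, and $\cF\ne0$. Using weak approximation for $H$, we find $g$ with $g_{v_1}=1$ and $\cF(g)(1)\ne0$. This term does not depend on $j$. Every other term vanishes for large $j$, and the sum is dominated by the absolutely convergent integral for $j=0$. Hence $E_{y_0}(g)\neq0$ for large $j$.
\end{proof}

From now on $E$ is formed with this section at $v_1$. Choose a cuspidal eigenform $\Phi$ on $H'$, spherical outside $S$, with $\langle E_{y_0}|_{H'},\Phi\rangle\ne0$. Let $V'$ be the semisimple Galois representation such that \eqref{eq:doubling} for $\overline\Phi$ produces $L(V'^*,0)$. It has the shape described in (H3), with average weight $2s-1$. The infinitesimal character of scalar weight $k$ shows that all its Hodge--Tate weights are at distance at least $s+\frac12$ from the center $\frac12-s$.

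\begin{lem}\label{lem:gamma}
There is $\gamma_0\in G_{K_\infty}$, acting trivially on the residual representation of $T$, such that:
\begin{enumerate}
\item $\gamma_0$ has $n$ distinct eigenvalues on $V_{y_0}$, and one of them is not an eigenvalue of $\gamma_0$ on $V'$;
\item neither $\gamma_0$ nor $\gamma_0^c$ has the eigenvalue $1$ on $V_{y_0}\oplus V'$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathbf G$ be the Zariski closure of the image of $G_K$ on the sum of $V_{y_0}$, $V'$, their conjugates and $\epsilon$. It is reductive. The quotient of $\mathbf G$ by the closure of $G_{K_\infty}$ is reductive and solvable, so its identity component is a torus. Every character of an open subgroup of $\mathrm{Gal}(K_\infty/K)$ factors, up to finite order, through the cyclotomic tower. If it is Hodge--Tate, it is thus a power of $\epsilon$ up to finite order. It follows that the closure of any open subgroup of $G_{K_\infty}$ contains $(\ker\epsilon)^\circ$. Conditions (1) and (2) are Zariski open, so it suffices to check them at the generic point of a maximal torus $\mathbf S_1$ of $(\ker\epsilon)^\circ$.

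Let $\mathbf S\supset\mathbf S_1$ be a maximal torus of $\mathbf G$. Suppose that a character $\mu$ of $\mathbf S$ occurs in a pure representation and is trivial on $\mathbf S_1$. Then $\mu$ is a rational power $\epsilon^j$. Pairing with Hodge--Tate cocharacters shows that $j$ is an integer, and is the Hodge--Tate weight of $\mu$ at each $\fp$. Evaluating at a Frobenius element shows that the representation has weight $-2j$.

Apply this to the ratio of two characters occurring in $V_{y_0}$. It gives $j=0$, which contradicts the distinctness of the Hodge--Tate weights. So these $n$ characters remain distinct on $\mathbf S_1$. If a character in $V'$ agrees on $\mathbf S_1$ with one of them, its weight is congruent to $2s$ modulo $2$. It then belongs to a summand with $k_i$ even. These summands give at most $(n+1)/2<n$ characters of $\mathbf S_1$. This proves (1).

A character in $V_{y_0}$ trivial on $\mathbf S_1$ would give the Hodge--Tate weight $-s$, which does not occur. A character in $V'$ trivial on $\mathbf S_1$ would give $k_i$ consecutive Hodge--Tate weights centered at $\frac12-s$, which is also impossible. The same applies to the conjugates. This proves (2).
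\end{proof}

\subsection{The Eisenstein congruence}

Let $Q$ be an auxiliary set of level $N$. Consider the Hecke algebra in (H2) for the tame level of $E$, intersected with the principal congruence subgroups at $Q$. Let $J_{Q,N}\subset\Lambda[\Delta_{Q,N}]$ be the smallest ideal modulo which the weight and the Hecke eigenvalues of the Klingen family attached to $T\otimes\nu_Q$ define a homomorphism from this algebra.

\begin{prop}\label{prop:Eis}
After enlarging $\cO$, there are elements $\cL_{Q,N},\cM_{Q,N}\in\Lambda^{\ur}[\Delta_{Q,N}]$, and a nonzero $c_1\in\Lambda^{\ur}$ independent of $Q$ and $N$, with the following properties.
\begin{enumerate}
\item $\cL_{\emptyset,N}=\cL$, and $\cM_{\emptyset,N}(y_0)$ is a nonzero constant independent of $N$.
\item If $v=w\bar w$ is added to $Q$, then under the projection to $\Delta_{Q,N}$,
\begin{align*}
\cL_{Q\cup\{v\},N}&\longmapsto P_w(T\otimes\nu_Q)P_{\bar w}(T\otimes\nu_Q)\,\cL_{Q,N},\\
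\cM_{Q\cup\{v\},N}(y_0)&\longmapsto P_w(V'\otimes\nu_Q)P_{\bar w}(V'\otimes\nu_Q)\,\cM_{Q,N}(y_0).
\end{align*}
\item $c_1\cM_{Q,N}J_{Q,N}\subset\cL_{Q,N}\Lambda^{\ur}[\Delta_{Q,N}]$.
\end{enumerate}
\end{prop}

\begin{proof}
For $y\in\cX$ and a character $\nu$ of $\Delta_{Q,N}$, let $\tau_\nu$ be the twist of $\tau$ which replaces $V_y$ by $V_y\otimes\nu$. Its components at $S\cup\infty$ are those of $\tau$, and there we keep the same sections. At $v\in Q$ we use $f_{H_m(\cO_v)}$, and elsewhere the spherical section. By (E1), Lemma~\ref{lem:local}(2) and the $q$-expansion principle, the resulting Eisenstein series form a family with coefficients in $\Lambda^{\ur}[\Delta_{Q,N}]$. By Lemma~\ref{lem:local}(1), its level in the variables to which the functionals of (E2) are applied does not depend on $Q$. So the same functionals define $\cL_{Q,N}$ and a Klingen family $E_{Q,N}$. The doubling identity gives
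\begin{equation}\label{eq:interp}
\cL_{Q,N}(y,\nu)=\cL(y)\cdot\frac{L^{S\cup Q}((V_y\otimes\nu)^*,0)}{L^S(V_y^*,0)} .
\end{equation}

By Lemma~\ref{lem:local}(1), the forms $E_{Q,N}(y_0,\nu)|_{H'}$ all lie in one finite dimensional space of classical forms. On this space a nonzero multiple of $\langle\cdot,\Phi\rangle$ is an integral linear combination of evaluations at finitely many $\cO^{\ur}$-points of the Igusa tower. Applying that combination to $E_{Q,N}$ defines $\cM_{Q,N}$. Integrating first against $\overline\Phi$ and using \eqref{eq:doubling}, we get
\[
\cM_{Q,N}(y_0,\nu)=\cM_{\emptyset,N}(y_0)\cdot\frac{L^{S\cup Q}((V'\otimes\nu)^*,0)}{L^S(V'^*,0)} .
\]
These two formulas and the density of $\cX$ prove (1) and (2).

Next, there are $\cZ_{Q,N}\in\Lambda^{\ur}[\Delta_{Q,N}]$, with $\cZ=\cZ_{\emptyset,N}\ne0$, such that
\[
\cZ_{Q,N}(y,\nu)=\cZ(y)\cdot\frac{L^{S\cup Q}(k-n,\tau_\nu|_{\bA_F^\times}\eta^n)}{L^{S}(k-n,\tau|_{\bA_F^\times}\eta^n)} .
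\]
Indeed, apply Tate's functional equation, using at $v\in Q$ the test function $\tau_\nu^{-1}\mathbf 1_{\cO_v^\times}$. Its Fourier transform has $p$-integral values in the group ring. Up to a factor depending only on the components at $S\cup\infty$, the numerator becomes the value at $1-k+n$ of a Dirichlet series with periodic $p$-integral coefficients. The congruences of Deligne--Ribet \cite{DR} interpolate these values after multiplication by a smoothing factor. We define that factor by an inertia element at $p$, so it does not depend on $\nu$.

Put $c_1=\cL\cZ$, and consider the constant term of $E_{Q,N}$ at $g$. By the Iwasawa decomposition we may assume that $g$ is integral outside $S$. By (E3) and Lemma~\ref{lem:local}(3),
\[
c_1\cdot\cF_{Q,N}(g)=\cL_{Q,N}\,\cZ_{Q,N}\sum_ha_h\cdot h\cF(g_S),
\]
where $h$ runs over finitely many elements of $\prod_{v\in Q}H(F_v)$ and $a_h\in\Lambda^{\ur}[\Delta_{Q,N}]$. This holds at every $(y,\nu)$, hence in the family. Each $h\cF(g_S)$ is a prime-to-$p$ translate of a constant term of $E$, so it is integral.

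By (H1), $c_1E_{Q,N}$ is therefore an ordinary cusp form over every Artinian quotient of the ring $\Lambda^{\ur}[\Delta_{Q,N}]/(\cL_{Q,N})$. It has the Eisenstein eigenvalues, so $J_{Q,N}$ annihilates it. Evaluating at the chosen points of the Igusa tower gives (3).
\end{proof}

\section{Selmer complexes in tame families}

\subsection{Some setting}\label{sec:limit}

Fix a nonprincipal ultrafilter on the positive integers. Limits over $N$, and the words ``for almost all $N$'', refer to it. Let $\widetilde\cO$ be the inverse limit over $j$ of the ultrapowers of $\cO^{\ur}/p^j$. It is a complete discrete valuation ring, unramified over $\cO$. For a complete local $\cO$-algebra $R$, put $\widetilde R=R\widehat\otimes_\cO\widetilde\cO$. This is faithfully flat over $R$.

An \emph{auxiliary place} is a sequence $v=(v_N)$ with $\{v_N\}$ auxiliary of level $N$. A \emph{datum} is a finite ordered set $Q$ of auxiliary places, distinct at each level. Choosing generators of tame inertia identifies $\Delta_{Q_N,N}$ with $\Delta_Q/p^N$. Here $\Delta_Q$ is the free $\bZ_p$-module, written multiplicatively, with basis $(\delta_w)_{w\mid Q}$ and $\delta_w^c=\delta_{\bar w}$. Put
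\[
R_Q=\Lambda\llb\Delta_Q\rrb .
\]
Both $R_Q$ and $\widetilde R_Q$ are normal domains. The sequences in Proposition~\ref{prop:Eis} have limits $\cL_Q,\cM_Q\in\widetilde R_Q$. Let $J_Q\subset R_Q$ be the ideal of limits of sequences of elements of $J_{Q_N,N}$. Then
\begin{equation}\label{eq:Eis}
c_1\cM_QJ_Q\subset\cL_Q\widetilde R_Q .
\end{equation}

Let $\sG$ be the ultrapower of $G_K$, and $\sG^0\subset\sG$ the ultraproduct of the groups $G_{K_N}$. The subgroup $\sG^0$ is normal, contains the inertia groups at $Q$, and lies in $\ker\epsilon$. We have a character $\nu_Q:\sG\to\Delta_Q$, and we put
\[
T_Q=T\otimes\nu_Q,\qquad\theta_Q=\theta\nu_Q\nu_Q^c .
\]

A function from $\sG^i$ to a finite set is \emph{admissible} if it is a limit of continuous functions on $(G_{K,S\cup Q_N})^i$. A function with values in a profinite module, or in a lattice over a local field, is admissible if all its finite quotients are. Cohomology will mean the cohomology of admissible cochains. For a finite module it is the limit of the groups at level $N$, and these have bounded order because $|Q|$ is fixed. Hence local and global duality pass to the limit; compare \cite{Swe}.

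Given $\gamma=(\gamma_N)\in\sG^0$ and countably many admissible functions, there is a new auxiliary place $v=w\bar w$ such that these functions take the same values on $\Frob_w$ as on $\gamma$. To see this, apply the Chebotarev theorem at level $N$ to $K_N$ and the first $N$ finite-valued functions. We say that \emph{$v$ has Frobenius $\gamma$}. The list of functions always includes $T$, $V'$, $\theta$, $\nu_Q$ and their conjugates.

We call a datum \emph{good} if its first place has Frobenius $\gamma_0$, and each later place has a Frobenius $\gamma$ with $\nu(\gamma\gamma^c)\ne1$, where $\nu$ is the character attached to the preceding places. When $v$ with Frobenius $\gamma$ is added to $Q$, write
\[
P_w=\det(1-\gamma\mid T_Q),\qquad P_{\bar w}=\det(1-\gamma^c\mid T_Q).
\]
In a good datum these factors are nonzero at every step, and so are their analogues for $V'$. At the first step this is Lemma~\ref{lem:gamma}(2), and later it holds because $\nu(\gamma)\neq1$. In particular $\cM_Q(y_0)\ne0$ for every good $Q$.

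\subsection{The Selmer complexes}\label{sec:complex}

For each $w\in S$ we define a morphism $R\Gamma(K_w,T)\to U_w^-$, and denote its fibre by $U_w^+$. For $\fp\mid p$, take $U_\fp^-=R\Gamma(K_\fp,T/T_\fp^+)$. For $w\nmid p$, choose a free Frobenius-stable $\bI$-lattice $M_w$ in $H^1(I_w,T_0)\otimes\Frac\bI$ containing the image of $H^1(I_w,T_0)$. It exists by the rational canonical form, since $\bI$ is normal. Take
\[
U_w^-=\big[M_w\otimes\Lambda(\Psi)\xrightarrow{\Frob_w-1}M_w\otimes\Lambda(\Psi)\big]
\]
in degrees $1,2$. Up to a unit, its determinant is the Euler factor of $T^*$ at $w$. Let $P_S\neq0$ be the product of these determinants.

At level $N$, form the fibre of
\[
R\Gamma(G_{K,S\cup Q_N},T\otimes\nu_{Q_N})\longrightarrow\bigoplus_{w\in S}U_w^-\otimes_\Lambda\Lambda[\Delta_{Q_N,N}].
\]
It is a perfect complex compatible with base change \cite{Nek}, and its minimal model has ranks bounded independently of $N$. The limits of its matrices define a perfect complex $C_Q$ over $R_Q$, which computes admissible Selmer cohomology. Define $C_Q^S$ in the same way, using only the places above $p$ in the sum.

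By (Irr) and the Euler characteristic formulas, $C^S_Q$ is given by a square matrix in degrees $1,2$. Let $D_Q^S$ be its determinant, and put $D_Q=D_Q^S/P_S$. Allowing ramification at an unramified place $w$ changes either complex by the cone
\begin{equation}\label{eq:cone}
\big[T_Q\xrightarrow{\gamma-1}T_Q\big]\quad\text{in degrees }1,2 .
\end{equation}
Hence, on setting $\delta_w=\delta_{\bar w}=1$ in $R_{Q\cup\{v\}}$, we get, up to a unit,
\begin{equation}\label{eq:norm}
D^S_{Q\cup\{v\}}\mapsto P_wP_{\bar w}D^S_Q,\qquad \cL_{Q\cup\{v\}}\mapsto P_wP_{\bar w}\cL_Q .
\end{equation}

We define a complex $C_Q^\theta$ for the character $\theta_Q$ in the same way, with $U_\fp^+=0$ for $\fp\mid p$ and $U_w^-=0$ for $w\nmid p$. It is obtained by base change from $R_Q^+=\Lambda\llb\Delta_Q^{1+c}\rrb$.

A \emph{point} of $R_Q$ will mean a prime $z$ with $\dim R_Q/z=1$. Its residue field $\kappa$ is a local field of characteristic $0$ or $p$. Points are dense in every closed subset of positive dimension. Let $V=T_Q\otimes\kappa$. We call $z$ \emph{regular} if:
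\begin{itemize}
\item[(a)] some inertia group at $Q$ acts nontrivially on $V$;
\item[(b)] for $w\in S$, we have $H^0(U_w^-\otimes\kappa)=0$ and $H^i(U_w^+\otimes\kappa)=0$ for $i\ge2$;
\item[(c)] the local cohomology of $V$ at every place above $Q$ vanishes.
\end{itemize}
We use the same terminology for $\theta_Q$.

At a regular point, $H^1(C_Q\otimes\kappa)$ is a Selmer group inside $H^1(\sG,V)$. The group $H^2(C_Q\otimes\kappa)$ is dual to the dual Selmer group inside $H^1(\sG,V^*)$, and the other groups vanish. Near $z$, the complex $C_Q$ is given by an $h\times h$ matrix vanishing at $z$, whose determinant is $D_Q$ up to a unit. We call $h=\dim H^1(C_Q\otimes\kappa)$ the \emph{corank}, and define it at any prime in the same way.

\begin{lem}\label{lem:regular}
For a good datum $Q$, the points which are not regular for $T_Q$ lie in a closed subset of codimension at least $2$.
\end{lem}

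\begin{proof}
Condition (a) fails in codimension $2|Q|$. Condition (c) fails at $w$ only where $\delta_w=1$ and the nonzero element $P_w$ vanishes.

Let $w\in S$ with $w\nmid p$. After inverting some nonzero $c_w\in\bI$, we have $H^1(I_w,T_0)=M_w$, and $U_w^+$ is the unramified complex in degrees $0,1$. Also, $U_w^\pm$ are acyclic away from the zeros of a monic polynomial over $\bI$ in $\Psi(\Frob_w)$. So (b) fails only where this polynomial and $c_w$ both vanish.

If (b) fails at $\fp$, then $V$ or $V^*$ has a trivial subquotient as a representation of $G_{K_\fp}$. For each $g\in G_{K_\fp}$, this forces $\Psi(g)$ to satisfy a fixed monic polynomial over $\bI$. It remains to see that $G_{K_\fp}$ has image of rank $2$ in $\Gamma$. The cyclotomic character is infinitely ramified at $\fp$. On the other hand, a Hecke character whose infinity type is a CM type avoiding $\fp$ is potentially unramified at $\fp$, with Frobenius of infinite order.
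\end{proof}

\subsection{Deforming Selmer classes}

For a new place $w$, let $\chi_w:\sG\to\bZ_p$ be the $\delta_w$-coordinate of $\nu_{Q\cup\{v\}}$. We view a point $z$ of $R_Q$ as a point of $R_{Q\cup\{v\}}$. The derivative at $z$ of the matrix of $C_{Q\cup\{v\}}$ in the direction $\delta_w$ is the Bockstein map $b\mapsto\chi_w\cup b$ from $H^1$ to $H^2$.

Let $z$ be regular for $T_Q$ or for $\theta_Q$, and let $V$ be the corresponding irreducible representation. As $p$ is odd, $\Delta_Q$ is not a union of three proper closed subgroups. So there is a product $t$ of inertia elements at $Q$ such that $t$ and $t^c$ act nontrivially on $V$, and $\nu_Q(tt^c)\ne1$. Let $\zeta$ be the scalar by which $t$ acts. It lies in a pro-$p$ group, so $\zeta^2\neq1$. Let $\sH\subset\sG^0$ be the normal subgroup of $\sG$ generated by the commutators $[t,g]$. It acts trivially on $T$, $V'$, $\theta$, $\nu_Q$ and their conjugates.

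\begin{lem}\label{lem:move}
Let $Q$ be good, and let $b$ and $b^*$ be nonzero classes in the Selmer group and the dual Selmer group at $z$.
\begin{enumerate}
\item The set $b(\sH)$ spans $V$, and $b^*(\sH)$ spans $V^*$.
\item There is a place $v=w\bar w$ such that $Q\cup\{v\}$ is good, $z$ remains regular, and $\langle\chi_w\cup b,b^*\rangle\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose cocycles with $b(t)=b^*(t)=0$. Then $b(tgt^{-1})=\zeta b(g)$ and $b([t,g])=(\zeta-1)b(g)$. The same holds for $b^*$ with $\zeta^{-1}$. The spans in (1) are thus nonzero subrepresentations, which proves (1).

All local invariants of $b\cup b^*$ vanish, and $S$ generates the class group. So $b\cup b^*=d\xi$ for an admissible cochain $\xi$ with values in $\kappa(1)$. For $u\mid Q$, write $b^*|_u=d\beta_u$, and let $\xi_u$ be the local cocycle $\xi+b\cup\beta_u$. At each level there are $S\cup Q_N$-units with arbitrary valuations at $Q_N$. Adding their Kummer classes to $\xi$, we make every $\xi_u$ unramified.

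For $g\in\sG^0$ we have $\xi(gg')=\xi(g)+\xi(g')-\langle b(g),gb^*(g')\rangle$. So for $h_1,h_2\in\sH$, the commutator $h_0=[h_1,h_2]$ satisfies $b(h_0)=b^*(h_0)=0$ and
\[
\xi(h_0)=\langle b(h_2),b^*(h_1)\rangle-\langle b(h_1),b^*(h_2)\rangle .
\]
By (1) we can make the second term nonzero. Replacing $h_1$ by $th_1t^{-1}$ multiplies the two terms by $\zeta^{-1}$ and $\zeta$, so we can also arrange that $\xi(h_0)\ne0$. Then one of $\gamma=t$ and $\gamma=th_0$ satisfies
\[
b(\gamma)=b^*(\gamma)=0,\qquad\xi(\gamma)\ne0 .
\]
Let $v$ have Frobenius $\gamma$. The new datum is good. Neither $\gamma$ nor $\gamma^c$ has the eigenvalue $1$ on $V$, so $z$ remains regular, with the same Selmer groups.

The character $\chi_w$ vanishes on the decomposition groups at $S$, and $\chi_w\cup b\cup b^*=-d(\chi_w\cup\xi)$. The definition of the Poitou--Tate pairing gives
\[
\langle\chi_w\cup b,b^*\rangle=\pm\sum_{u\mid Q\cup\{v\}}\inv_u(\chi_w\cup\xi_u).
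\]
For $u\ne w$ both classes are unramified, and the term is zero. At $w$, the class $\xi_w$ is unramified with value $\xi(\gamma)\ne0$ on Frobenius, while $\chi_w$ has value $1$ on a generator of inertia. This term is nonzero.
\end{proof}

\begin{lem}\label{lem:theta}
There is a good datum $Q_0$ with $|Q_0|\ge2$ such that $H^1(C_Q^\theta\otimes\Frac R_Q)=0$ for every good datum $Q$ extending $Q_0$.
\end{lem}

\begin{proof}
Adding a place to a good datum cannot increase the generic dimension of $H^1$, because $\theta_Q(\gamma)\ne1$ makes the analogue of \eqref{eq:cone} generically acyclic. It suffices to show that a positive dimension can be decreased.

Take a general point $z$ of characteristic $0$. It is regular for $\theta_Q$, and the cohomology has its generic dimension there. The groups $H^1$ and $H^2$ split into eigenspaces for $c$. Each eigenspace is computed by a Selmer complex over $F$ for a character, with the strict condition at $p$. The Euler characteristic formula gives $\dim H^1-\dim H^2\le d-d=0$ for each of them. So we can choose nonzero $b$ and $b^*$ with the same sign.

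The derivative in the direction $\delta_w$ is now the cup product with $\chi_w+\chi_{\bar w}$. Applying $c$ shows that the two terms pair equally with $b^*$. By Lemma~\ref{lem:move}, the derivative is nonzero for a suitable $v$. The minimal matrix at $z$ is then nonzero, and the generic dimension drops.
\end{proof}

\subsection{From congruences to Selmer classes}

\begin{prop}\label{prop:Ribet}
Let $\fq\supset J_Q$ be a prime of $R_Q$ with $\fq\cap\Lambda=0$ and $H^1(C^\theta_Q\otimes k(\fq))=0$. Then $D_Q^S\in\fq$.
\end{prop}

\begin{proof}
Suppose not. Then there is a point $z\supset\fq$ of characteristic $0$ at which the $H^1$ of both $C_Q^S$ and $C_Q^\theta$ vanishes. As $\fq\cap\Lambda=0$, we may also assume that for each $\fp$ the $n+2$ inertial characters in (E3) are distinct at $z$. Write $\chi V$, $\chi$, $\chi\theta$ for the three Eisenstein constituents at $z$.

Let $\bT_N$ be the cuspidal Hecke algebra at level $Q_N$, with coefficients extended to $\cO_\kappa$ and localized at the Eisenstein maximal ideal. For each $j$ and almost all $N$, the point $z$ kills $J_{Q_N,N}$ modulo $p^j$, and so defines $\bT_N\to\cO_\kappa/p^j$. Let $\cA_N$ be the $\bT_N$-algebra generated by the image of $G_K$ in the product of the representations in (H2). It is a Cayley--Hamilton algebra, and for $g_i\in I_\fp$ it satisfies
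\begin{equation}\label{eq:ordinary}
(g_1-\lambda_{\fp,1}(g_1))\cdots(g_{n+2}-\lambda_{\fp,n+2}(g_{n+2}))=0 .
\end{equation}

The image of $G_K$ is an extension of a fixed finite group by a pro-$p$ group. The number of generators of the latter is bounded in terms of $|Q|$. So these images are all quotients of one finitely generated profinite group. By \cite[Proposition 3.6]{WE}, $\cA_N$ is generated as a $\bT_N$-module by $l$ elements, with $l$ independent of $N$. Thus
\[
\cA=\Big(\varprojlim_j\lim_N\cA_N\otimes_{\bT_N}\cO_\kappa/p^j\Big)[1/p]
\]
is a finite dimensional Cayley--Hamilton $\kappa$-algebra, spanned by an admissible image of $\sG$. Its simple modules are $\chi V$, $\chi$ and $\chi\theta$ \cite[Theorem 2.12]{Che}.

By \eqref{eq:ordinary}, every $\cA$-module has a filtration on whose successive quotients $I_\fp$ acts by $\lambda_{\fp,1},\dots,\lambda_{\fp,n+2}$. These characters are distinct, so the filtration is unique and stable under $G_{K_\fp}$. Consider an extension of $\cA$-modules with quotient $\chi$. By the order of the characters in (E3), if the submodule is $\chi V$, its class dies in every $H^1(K_\fp,V/V_\fp^+)$. If the submodule is $\chi\theta$, it splits at every $\fp$. By the choice of $z$, the extension splits in both cases. Hence all composition factors of the projective cover of $\chi$ are equal to $\chi$.

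Fix $\fp$, and let $i_0$ be the position of $\chi$ in the list of characters. Choose $g_0\in I_\fp$ whose eigenvalue on $\chi$ differs from its other eigenvalues at $z$. Put
\[
e=\prod_{i\ne i_0}\big(g_0-\lambda_{\fp,i}(g_0)\big)\in\cA_N,\qquad
e_0=\prod_{i\ne i_0}\big(\lambda_{\fp,i_0}(g_0)-\lambda_{\fp,i}(g_0)\big)\in\bT_N .
\]
Wherever $e_0\ne0$, the element $\mathbf e=e/e_0$ is an idempotent of trace one. In $\cA$, the module $\cA\mathbf e$ is the projective cover of $\chi$, so $(1-\mathbf e)\cA\mathbf e=0$. This space is the limit, after inverting $p$, of the modules
\[
\cB_N=\cA_N/\big(e\cA_N+\cA_N(e_0-e)\big).
\]
Therefore some power $p^a$ kills $\cB_N\otimes\cO_\kappa/p^j$, for every $j$ and almost all $N$. By the determinant trick, some $a_N\in\bT_N$ kills $\cB_N$ and maps to $p^{al}$ in $\cO_\kappa/p^j$.

At a classical point of very regular weight with $a_Ne_0\ne0$, the image of $\mathbf e$ is a Galois stable line, with character $\mu(g)=\tr(ge)/e_0$. The character $(\mu^c)^{-1}\epsilon^{-n-1}$ is also a constituent. By purity it has the same Hodge--Tate weights as $\mu$. Since these weights are distinct in $\rho$, it equals $\mu$. As $\bT_N$ is reduced, we obtain
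\[
a_Ne_0\big(\tr(ge)\tr(g^ce)-e_0^2\epsilon^{-n-1}(g)\big)=0\quad\text{in }\bT_N
\]
for all $g$. Letting $N$ and then $j$ go to the limit gives $\chi\chi^c=\epsilon^{-n-1}$ at $z$. So $\theta=1$ at $z$, contradicting the distinctness of the inertial characters.
\end{proof}

\section{The divisibility}

\subsection{Some more setting}

Our goal is the relation
\begin{equation}\label{eq:goal}
P_S\cL\in D^S_\emptyset\Lambda^{\ur}.
\end{equation}
By normality and faithful flatness, it can be checked in $\widetilde\Lambda$, after replacing $\bI$ by a finite normal extension. We may thus assume that $y_0$ is $\cO$-valued, and that the eigenvalues of $\gamma_0$ and $\gamma_0^c$ on $T$ lie in $\Lambda$. By Lemma~\ref{lem:gamma}, $\gamma_0$ has an eigenvalue $\alpha\in\Lambda$, congruent to $1$ modulo the maximal ideal, such that $\alpha(y_0)$ is not an eigenvalue of $\gamma_0$ on $V'$.

In the next two subsections, $Q$ is a good datum extending $Q_0$. For a prime $\fq$ of $R_Q$, we say that \emph{the divisibility holds at $\fq$} if $\cL_Q\in D_Q\cdot(\widetilde R_Q)_\fq$.

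\subsection{A trivial zero}

\begin{prop}\label{prop:trivial}
Let $\fP$ be a height one prime of $R_Q$ of corank one, with $\fP\cap\Lambda=0$. Then the divisibility holds at $\fP$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:regular}, there is a proper closed subset $Y\subset V(\fP)$ outside which the following hold. Every point is regular, of characteristic $0$ and of corank one; the ring $R_Q$ is nonsingular; and the eigenvalues of $\gamma_0$ on $T$ are distinct.

\medskip
\noindent\underline{Choice of the place.}
For $a\in\Delta_Q$ put $x=\alpha a-1$. Choose $a$ such that:
\begin{enumerate}
\item[(i)] $a$ and $a^c$ are part of a basis of $\Delta_Q$;
\item[(ii)] $x$ lies in no height two prime which is a generic point of $Y$;
\item[(iii)] $\det(1-a^c\gamma_0^c\mid T)\notin\fP$;
\item[(iv)] $x(y_0)$ does not divide the nonzero element $\cM_Q(y_0)$ of $\widetilde\cO\llb\Delta_Q\rrb$.
\end{enumerate}
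Condition (i) defines a nonempty open set. For a prime of height at most two, the elements of $\Delta_Q$ congruent to $1$ form a closed subgroup of rank at most two. So (ii)--(iv) exclude finitely many cosets of such subgroups. As $\Delta_Q$ has rank at least $4$, the element $a$ exists.

Since $x$ is not a unit, (ii) gives a point $z\in V(\fP,x)$ outside $Y$. Let $b$ and $b^*$ span the Selmer group and the dual Selmer group at $z$. Multiplying $\gamma_0$ by inertia elements at $Q$, we get $\gamma\in\sG^0$ with $\nu_Q(\gamma)=a$. It has $1$ as a simple eigenvalue on $V=T_Q\otimes\kappa$. By Lemma~\ref{lem:move}(1), we can multiply $\gamma$ by an element of $\sH$ to ensure that
\begin{equation}\label{eq:sees}
b(\gamma)\notin(\gamma-1)V,\qquad b^*(\gamma)\notin(\gamma-1)V^* .
\end{equation}
Indeed, each condition excludes at most one coset of a subgroup of infinite index in $\sH$. Let $v=w\bar w$ have Frobenius $\gamma$. Then $x$ divides $P_w$, and $P_{\bar w}\notin\fP$ by (iii).

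\medskip
\noindent\underline{Smoothness of the algebraic divisor.}
Put $R'=R_{Q\cup\{v\}}/(\delta_{\bar w}-1)=R_Q\llb\delta_w-1\rrb$. Let $C'$ be the Selmer complex over $R'$ in which ramification is allowed at $w$ but not at $\bar w$, and let $D'$ be its determinant. By \eqref{eq:cone} there is an exact sequence
\begin{multline*}
0\to\kappa b\to H^1(C'\otimes\kappa)\to H^1(K_w,V)/H^1_{\ur}(K_w,V)\\
\to H^2(C_Q\otimes\kappa)\to H^2(C'\otimes\kappa)\to H^2(K_w,V)\to0 .
\end{multline*}
The middle arrow is a map between lines. It is dual to the localization of $b^*$, so it is an isomorphism by \eqref{eq:sees}. Thus $H^1(C'\otimes\kappa)=\kappa b$ and $H^2(C'\otimes\kappa)=H^2(K_w,V)$.

The Bockstein map sends $b$ to the local cup product $\chi_w\cup b|_w$. This is nonzero, because $b|_w$ is a nonzero unramified class and $\chi_w$ is totally ramified. Hence $\partial D'/\partial\delta_w$ does not vanish at $z$. So for every prime $\tilde z$ of $\widetilde R'$ above $z$, the element $D'$ is a regular parameter of the regular local ring $\widetilde R'_{\tilde z}$. In particular it is prime there.

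\medskip
\noindent\underline{The congruence.}
By (i), the ideal $\fZ=(\delta_w-1,x)\subset\widetilde R'$ is prime, and $\widetilde R'/\fZ$ is a power series ring over $\widetilde R_Q^+$. In particular $\fZ$ contains neither $c_1$ nor $P_S$. It does not contain $P_{\bar w}$, since $a^c$ is still a free variable modulo $\fZ$. Moreover $\theta_Q(\gamma)\ne1$ modulo $\fZ$. So Lemma~\ref{lem:theta} shows that the $H^1$ of $C^\theta_{Q\cup\{v\}}$ vanishes at $\fZ$, and hence at every prime contained in $\fZ$.

We claim that $\cM_{Q\cup\{v\}}\notin\fZ$. Modulo $\fZ$ and at $y_0$, it equals
\[
\det(1-a\gamma_0\mid V')\cdot\det(1-a^c\gamma_0^c\mid V')\cdot\cM_Q(y_0)
\]
in the domain $\widetilde\cO\llb\Delta_Q\rrb/(\alpha(y_0)a-1)$. The first factor is nonzero by the choice of $\alpha$, the second by (i), and the third by (iv).

Let $\cL'$ be the image of $\cL_{Q\cup\{v\}}$ in $\widetilde R'$. Since $x\mid P_w$, \eqref{eq:norm} shows that $\cL'\in\fZ$. This is the trivial zero. Choose a prime $\fP_0\subset\fZ$ minimal over $\cL'$; it has height at most one. By \eqref{eq:Eis} and the claim, $\fP_0$ contains the image of $J_{Q\cup\{v\}}$. Proposition~\ref{prop:Ribet}, applied to its preimage in $R_{Q\cup\{v\}}$, shows that $\fP_0$ contains the image of $D^S_{Q\cup\{v\}}$. That image is $D'$ times Euler factors at $S$ and $\bar w$, none of which lies in $\fZ$.

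Therefore $\fP_0\widetilde R'_{\tilde z}$ contains the prime element $D'$, and is generated by it. So $D'$ divides $\cL'$ in $\widetilde R'_{\tilde z}$. Setting $\delta_w=1$, we find that $P_wD_Q$ divides $P_wP_{\bar w}\cL_Q$ at every prime of $\widetilde R_Q$ above $z$. Each irreducible component of $V(\fP\widetilde R_Q)$ is defined over a finite unramified extension of $\cO$. It therefore maps onto $V(\fP)$, and passes through such a prime. Since $P_w\ne0$ and $P_{\bar w}\notin\fP$, the divisibility holds at $\fP$.
\end{proof}

\subsection{Induction on the corank}

\begin{prop}\label{prop:all}
The divisibility holds at every height one prime $\fP$ of $R_Q$.
\end{prop}

\begin{proof}
We use induction on the corank $h$ of $\fP$, for all $Q$ at once. If $h=0$, then $D_Q$ is a unit at $\fP$. Suppose that $h\ge1$. By Lemma~\ref{lem:regular}, there is a regular point $z\supset\fP$ of corank $h$. It has characteristic $p$ if $p\in\fP$. By Lemma~\ref{lem:move}, we can add a place such that the derivative $\partial_1$ of the $h\times h$ matrix at $z$ in the new direction is nonzero.

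If $h=1$, let $Q'$ be this enlarged datum. A height one prime meeting $\Lambda$ nontrivially is extended from $\Lambda$. If it is contained in $z$, all its elements have zero derivative at $z$ in the new direction, so it does not contain $D_{Q'}$. Thus every height one prime of $R_{Q'}$ inside $z$ either has corank $0$ or is covered by Proposition~\ref{prop:trivial}.

If $h\ge2$, choose nonzero $b,b^*$ with $\langle\partial_1b,b^*\rangle=0$. Add a second place with $\langle\partial_2b,b^*\rangle\ne0$, and call the result $Q'$. Then $\partial_1$ and $\partial_2$ are linearly independent. So two entries of the matrix have independent linear terms in the two new variables, and the ideal of its entries has height at least two. Thus every height one prime of $R_{Q'}$ inside $z$ has corank less than $h$.

In both cases the divisibility for $Q'$ holds at all height one primes inside $z$. By normality it holds at $z$. The Euler factors at the added places are units at $z$. So \eqref{eq:norm} gives the divisibility for $Q$ at $z$, and hence at $\fP$.
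\end{proof}

\subsection{Proof of the main theorems}\label{sec:end}

By Proposition~\ref{prop:all} and normality, $P_S\cL_{Q_0}\in D^S_{Q_0}\widetilde R_{Q_0}$. Remove the places of $Q_0$ in reverse order. At each step \eqref{eq:norm} multiplies both sides by the same nonzero element, which we cancel. This proves \eqref{eq:goal}. In particular $D^S_\emptyset\neq0$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A class in $\Sel(A)$ maps to zero in $H^1(U_w^-\otimes\Lambda^\vee)$ for every $w\in S$. So $\Sel(A)$ is a subquotient of $H^1(C_\emptyset\otimes\Lambda^\vee)$. By the proof of Lemma~\ref{lem:regular}, condition (b) holds at every height one prime of $\Lambda$. Together with (Irr), this shows that $C_\emptyset$ is given there by a square matrix with determinant $D_\emptyset$. The Pontryagin dual of $H^1(C_\emptyset\otimes\Lambda^\vee)$ localizes to the cokernel of the transposed matrix. Hence $X$ is torsion, and its length is at most $\ord D_\emptyset$. By \eqref{eq:goal} this is at most $\ord\cL$.
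\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:points}]
Define $C^{S_0}$ as we defined $C_\emptyset^S$, with $S_0$ in place of $S$. Its determinant is $D_\emptyset P_{S_0}$ up to a unit, and so divides $\cL P_{S_0}$. The group $\Sel(V_y/T_y)$ is a subquotient of $H^1(C^{S_0}\otimes\cO'[1/p]/\cO')$. The length of this group is the valuation of the determinant at $y$.
\end{proof}

\begin{rmk}
The only property of $\cL$ used in the proof is that it extends to integral elements $\cL_{Q,N}$ satisfying \eqref{eq:interp}. The periods and the local factors at $S\cup\infty$ never enter. Both theorems therefore hold for any other nonzero normalization with this property. The opposite divisibility is a different matter. It calls for the non-vanishing of the Klingen family modulo height one primes of $\Lambda$, whereas we needed non-vanishing only along one trivial zero dominating $\Spec\Lambda$.
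\end{rmk}

\end{document}
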